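\documentclass{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\tor}{Tor}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\syz}{Syz}
\DeclareMathOperator{\rank}{rank}

\title[Pure Resolutions and Bounds on Betti Numbers]{The Buchsbaum-Eisenbud-Horrocks Conjecture for Ideals with Pure Resolutions and Superlinear Bounds on Betti Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I$ be an ideal of height $c$ in a polynomial ring $S$ over any field. The Buchsbaum-Eisenbud-Horrocks Conjecture predicts that $\beta_p(S/I)\ge\binom cp$. We prove this for every homogeneous ideal with a pure resolution, with no restriction on degrees or regularity. For arbitrary ideals and fixed $p$ we prove a lower bound of order $c(\log c)^{p-1}$, where the syzygy theorem gives a bound linear in $c$. If $I$ has $O(c)$ generators, or homogeneous generators of bounded degree, we show that $\beta_p(S/I)\ge\binom cp^{\varepsilon}$ for all $p\le\varepsilon c$, with $\varepsilon>0$ independent of $c$.
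\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field and let $S=K[x_1,\ldots,x_n]$ be standard graded. Several conjectures assert that the Koszul complex is, term by term, the smallest complex of its kind. Herzog proposed such a bound for linear strands of syzygy modules. McCullough \cite{McCullough} disproved it with pure complexes derived from a construction of Iyengar-Walker \cite{IyengarWalker}, and asked what the true lower bounds are. We study the oldest conjecture of this type, in the cyclic case considered by Buchsbaum and Eisenbud. Write $\beta_p(M)=\dim_K\tor_p^S(M,K)$.

\begin{conj}[Buchsbaum-Eisenbud \cite{BE}, Horrocks \cite{Hartshorne}]\label{beh}
If $I\subset S$ is a homogeneous ideal of height $c$, then
\[\beta_p(S/I)\ge\binom cp\qquad\text{for }0\le p\le c.\]
\end{conj}

\noindent The same bound is expected over regular local rings, and for all modules of codimension $c$. Known cases include the following; see the survey \cite{BG}.
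\begin{enumerate}
\item Buchsbaum-Eisenbud \cite{BE} treated resolutions that are differential graded algebras.
\item The syzygy theorem of Evans-Griffith \cite{EG} gives general bounds that are linear in $c$. These suffice for $c\le4$.
\item Herzog-K\"uhl \cite{HK} treated linear resolutions, and Erman \cite{Erman} treated modules whose regularity is small compared to the degrees of their relations.
\item Huneke-Ulrich \cite{HU} treated licci ideals. Charalambous \cite{Charalambous} and Santoni \cite{Santoni} treated multigraded modules.
\end{enumerate}
The consequence $\sum_p\beta_p\ge2^c$ was proved by Walker \cite{Walker}; see also \cite{VW}. It gives no bound for a prescribed $p$.

In Section~\ref{pure} we prove Conjecture~\ref{beh} for every ideal whose resolution is pure through step $c$. We also obtain the stronger form $\rank\syz_p(S/I)\ge\binom{c-1}{p-1}$, and we show that $\beta_p(S/I)=\binom cp$ for a single $0<p<c$ forces $I$ to be a complete intersection. The ring $S/I$ need not be Cohen-Macaulay.

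In Section~\ref{general} we drop purity. For every ideal $I$ of height $c$ in a regular local ring $R$ containing a field, and every fixed $p\ge1$, we show that
\[\beta_p(R/I)\ \ge\ (1-o(1))\,\frac{c\,(\log c)^{p-1}}{(p+1)\,(p-1)!}\qquad\text{as }c\to\infty .\]
To our knowledge this is the first bound for a prescribed Betti number that holds for all ideals and grows faster than linearly in $c$. Control of either the number or the degrees of the generators gives much more. If $I$ has at most $Cc$ generators, or is generated by forms of degree at most $C$, then
\[\beta_p\ \ge\ \binom cp^{\varepsilon}\qquad\text{for all }p\le\varepsilon c,\]
where $\varepsilon>0$ depends only on $C$. We do not prove Conjecture~\ref{beh} in general. In Section~\ref{example} we explain why the pure complexes of \cite{McCullough} escape our bounds.

We note that the use of Boij-S\"oderberg decompositions for this problem is due to Erman \cite{Erman}. Our new input in the pure case is that the shifts of a cyclic module are subadditive through step $c$, and that subadditivity implies the binomial bounds. Related inequalities for shifts were proved by Eisenbud-Huneke-Ulrich \cite{EHU} and El Khoury-Srinivasan \cite{EKS}. Section~\ref{general} rests on the method of Eisenbud-Schreyer \cite{ES} of testing a resolution against a supernatural sheaf. Frobenius limits were combined with that method by Iyengar-Ma-Walker \cite{IMW}.

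\section{Pure Diagrams and Supernatural Sheaves}

We collect two facts from Boij-S\"oderberg theory. Both hold over any field. Throughout, $\ell$ denotes length, $\log$ is the natural logarithm, and $\binom ab=0$ unless $0\le b\le a$.

A \emph{degree sequence} of length $s$ is a sequence of integers $\mathbf d=(0=d_0<d_1<\cdots<d_s)$. Its \emph{pure diagram} $\pi(\mathbf d)$ is the table whose only entry in homological degree $i\le s$ lies in internal degree $d_i$ and equals
\[\pi_i(\mathbf d)=d_1\cdots d_s\prod_{j\ne i}\frac1{|d_j-d_i|}.\]
In particular $\pi_0(\mathbf d)=1$.

\begin{thm}[\cite{ES}, \cite{BS}]\label{bs}
If $I\subset S$ is a homogeneous ideal of height $c\ge1$, then the graded Betti table of $S/I$ is a convex combination of pure diagrams $\pi(\mathbf d)$, each of length at least $c$.
\end{thm}

Next let $Z$ be a set of $c-1\ge1$ integers. Multiplication of binary linear forms is a finite flat map $(\PP^1)^{c-1}\to\PP^{c-1}$ that pulls $\OO(1)$ back to $\OO(1,\ldots,1)$. Following \cite{ES}, let $\TT_Z$ be the direct image of the line bundle of multidegree $(z-1)_{z\in Z}$. It is a vector bundle, and the K\"unneth formula gives
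\begin{equation}\label{supernatural}
\dim_K H^i(\TT_Z(-j))=\begin{cases}\prod_{z\in Z}|z-j|&\text{if }i=\#\{z\in Z\mid z<j\},\\0&\text{otherwise.}\end{cases}
\end{equation}

\section{The Conjecture for Ideals with Pure Resolutions}\label{pure}

Let $I\subset S$ be a homogeneous ideal of height $c\ge1$, and let $F$ be the minimal free resolution of $S/I$. Let $m_i$ and $t_i$ be the least and greatest degrees of a minimal generator of $F_i$. We call $F$ \emph{pure through step $c$} if $m_i=t_i$ for all $i\le c$. We write $\syz_p(S/I)$ for the image of $F_p\to F_{p-1}$. First we record what the multiplication of $S/I$ says about the shifts.

\begin{lem}\label{subadd}
If $a,b\ge1$ and $a+b\le c$, then $m_{a+b}\le t_a+t_b$.
\end{lem}

\begin{proof}
Set $k=a+b$ and $G=F_{\le a}\otimes_SF_{\le b}$. Since $H_0(G)=S/I$, there is a homogeneous chain map $\mu:G\to F$ with $\mu_0=\mathrm{id}_S$. Suppose that $m_k>t_a+t_b$. Then $\mu$ vanishes on $G_k=F_a\otimes F_b$, so it is a chain map $G\to F_{\le k-1}$.

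Apply $(-)^*=\operatorname{Hom}_S(-,S)$. Since $\ext^i_S(S/I,S)=0$ for $i<c$, the complex $(F_{\le k-1})^*$ has cohomology only in degree $k-1$. Call this module $C$.

A prime of height less than $k$ does not contain $I$. After localizing at such a prime, $F$ is split exact, so $G$ is homotopy equivalent to a free module in degree $k$. As $G^*$ has length $k$, the acyclicity lemma \cite{PS} shows that $G^*$ has cohomology only in degree $k$. Call this module $D$.

The homotopy class of $\mu^*:(F_{\le k-1})^*\to G^*$ therefore lies in $\ext_S^{-1}(C,D)=0$. Hence $\mu$ is null-homotopic, and $\mu_0=\mathrm{id}_S$ factors through $F_1\to F_0$. This gives $1\in I$, a contradiction.
\end{proof}

\begin{thm}\label{main}
Let $I\subset S$ be a homogeneous ideal of height $c\ge1$, and suppose that the resolution of $S/I$ is pure through step $c$. Then
\[\rank\syz_p(S/I)\ge\binom{c-1}{p-1}\qquad\text{and}\qquad\beta_p(S/I)\ge\binom cp\qquad\text{for }1\le p\le c.\]
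If $\beta_p(S/I)=\binom cp$ for some $0<p<c$, then $I$ is a complete intersection.
\end{thm}

\begin{proof}
The rank of $\syz_p(S/I)$ is $\sum_{i<p}(-1)^{p-1-i}\beta_i(S/I)$. By Theorem~\ref{bs}, the first inequality will follow if
\[r_p(\mathbf d):=\sum_{i<p}(-1)^{p-1-i}\pi_i(\mathbf d)\ \ge\ \binom{c-1}{p-1}\]
for each $\mathbf d=(d_0,\ldots,d_s)$ occurring in the decomposition. For such a $\mathbf d$ we have $d_i=m_i=t_i$ when $i\le c$. Thus Lemma~\ref{subadd} gives
\begin{equation}\label{window}
d_v-d_u\le d_{v-u}\qquad\text{for }0\le u<v\le c.
\end{equation}

For $0\le u\le v\le s$ set
\[\rho(u,v)=\sum_{\substack{u\le i\le v\\ i<p}}(-1)^{p-1-i}\prod_{\substack{u\le j\le v\\ j\ne i}}\frac1{|d_j-d_i|},\]
so that $r_p(\mathbf d)=d_1\cdots d_s\,\rho(0,s)$. Multiplying the $i$th term by $d_v-d_u=(d_i-d_u)+(d_v-d_i)$ gives the recursion for divided differences:
\begin{equation}\label{rec}
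(d_v-d_u)\,\rho(u,v)=\rho(u+1,v)+\rho(u,v-1)\qquad\text{for }u<v.
\end{equation}
We have $\rho(p-1,p)=1/(d_p-d_{p-1})$, and $\rho(u,u+1)=0$ for $u\ne p-1$. So for $u<v$, the number $\rho(u,v)$ is positive if $u<p\le v$ and is zero otherwise. Now \eqref{window}, \eqref{rec} and Pascal's rule give, by induction on $v-u$,
\begin{equation}\label{pascal}
d_1\cdots d_{v-u}\,\rho(u,v)\ \ge\ \binom{v-u-1}{p-1-u}\qquad\text{for }0\le u<v\le c.
\end{equation}
For $c<v\le s$, equation \eqref{rec} gives
\begin{equation}\label{longer}
d_v\,\rho(0,v)=\rho(1,v)+\rho(0,v-1)\ge\rho(0,v-1).
\end{equation}
Therefore $r_p(\mathbf d)\ge d_1\cdots d_c\,\rho(0,c)\ge\binom{c-1}{p-1}$. The second inequality follows from $\beta_p=\rank\syz_p+\rank\syz_{p+1}$.

Suppose that $\beta_p(S/I)=\binom cp$ with $0<p<c$. Then the bounds for $r_p(\mathbf d)$ and $r_{p+1}(\mathbf d)$ are attained by every $\mathbf d$ that occurs. With $p+1\ge2$ in place of $p$, the inequality \eqref{longer} is strict. So $s=c$, and the Betti table of $S/I$ is $\pi(\mathbf d)$.

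Equality in the two inductions also forces $d_v-d_u=d_{v-u}$ whenever $0\le u\le p\le v\le c$. Hence
\[d_{v+1}-d_v=d_{v-u+1}-d_{v-u}\qquad\text{for }0\le u\le p\le v<c.\]
Taking first $v=p$ and then $u=1$, we see that all the differences $d_{i+1}-d_i$ are equal. Thus $\beta_1(S/I)=\pi_1(\mathbf d)=c$.
\end{proof}

\begin{rmk}
The theorem holds for any positive weights $w_i$ on the variables, by flat base change along $x_i\mapsto x_i^{w_i}$. The proof also tolerates some impurity. Set $w=\max_{i\le c}(t_i-m_i)$. Lemma~\ref{subadd} gives $d_v-d_u\le d_{v-u}+3w$ in place of \eqref{window}. Since $d_i\ge i$, the same induction yields $\beta_p(S/I)\ge\binom cp\big/\binom{c+3w}{c}$.
\end{rmk}

\section{Lower Bounds without Purity}\label{general}

Fix integers $1\le p<c$ and set
\[A=\frac{c+1}{p+1}.\]
Let $P=K[y_1,\ldots,y_c]$, with homogeneous maximal ideal $\m$. The idea is to find a natural map from $p$th homology to $0$th homology that is surjective for a Koszul complex. Mapping the Koszul complex to a resolution $F$ then forces $F_p$ to be large.

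\begin{lem}\label{test}
For each integer $q\ge1$ there exist a finitely generated graded $P$-module $W=\bigoplus_{j\ge0}W_j$, a graded $P$-module $N$ of finite length, and maps
\[\delta_X:H_p(N\otimes_PX)\to H_0(W\otimes_PX),\]
natural in bounded complexes $X$ of flat $P$-modules and homogeneous when $X$ is graded, with the following properties. Put $h=\dim_KW_0$.
\begin{enumerate}
\item We have $h>0$ and $\displaystyle\dim_KW_j=h\binom{j+p-1}{p-1}\prod_{i=p+1}^c\Big(1+\frac j{qi}\Big)$ for $j\ge0$.
\item We have $\ell(N)\le h\,(A^{1/q}-1)^{-p}$.
\item If $X$ is the Koszul complex on a regular sequence of $c$ forms of degree at most $q$, then $\delta_X$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
Take $Z=\{1,\ldots,p-1\}\cup\{q(p+1),q(p+2),\ldots,qc\}$ and $W=\bigoplus_{j\ge0}H^0(\TT_Z(j))$. Then (1) follows from \eqref{supernatural}.

The local cohomology of $W$ vanishes in nonnegative degrees, and $H^i_\m(W)_{-j}=H^{i-1}(\TT_Z(-j))$ for $j>0$. By \eqref{supernatural} we have $H^i_\m(W)=0$ for $i<p$, and
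\begin{equation}\label{vanish}
H^i_\m(W)_{-j}=0\qquad\text{for }p<i\le c\text{ and }j\le qi.
\end{equation}
Set $N=H^p_\m(W)$. It lives in the degrees $-j$ with $p\le j<q(p+1)$. Since $\sum_{i=p+1}^c1/i\ge\log A$, for these $j$ we have
\[\dim_KN_{-j}=h\binom{j-1}{p-1}\prod_{i=p+1}^c\Big(1-\frac j{qi}\Big)\le h\binom{j-1}{p-1}A^{-j/q}.\]
Summing the right side over all $j\ge p$ gives (2).

As $N$ is the first nonzero local cohomology module, there is an exact triangle
\[N[-p]\to\mathbf R\Gamma_\m W\to Q\to\]
with $H^i(Q)=H^i_\m(W)$ for $i>p$ and $H^i(Q)=0$ for $i\le p$. Define $\delta_X$ by tensoring the composite $N[-p]\to\mathbf R\Gamma_\m W\to W$ with $X$ and taking $H_0$.

Let $X$ be a Koszul complex as in (3). Its homology has finite length, so $\mathbf R\Gamma_\m W\otimes X\to W\otimes X$ is a quasi-isomorphism. Thus the cokernel of $\delta_X$ embeds in $H_0(Q\otimes X)$. The latter module is filtered by subquotients of $H^i_\m(W)\otimes X_i$ for $p<i\le c$. Since $X_i$ is generated in degrees at most $qi$, these vanish in nonnegative degrees by \eqref{vanish}. But the cokernel of $\delta_X$ is a quotient of $W$, which lives in nonnegative degrees. Hence it is zero.
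\end{proof}

The first application holds for modules as well as ideals.

\begin{thm}\label{degree}
Let $M\ne0$ be a finitely generated graded $S$-module annihilated by a regular sequence of $c$ forms of degree at most $d$. Then for $1\le p<c$,
\[\beta_p(M)\ \ge\ \bigg(\Big(\frac{c+1}{p+1}\Big)^{1/d}-1\bigg)^{p}.\]
In particular, this bound holds for $M=S/I$ whenever $I$ has height $c$ and is generated by forms of degree at most $d$.
\end{thm}

\begin{proof}
We may assume that $K$ is infinite, in which case an ideal $I$ as in the last sentence contains a regular sequence of $c$ forms of degree $d$. We may also assume that the lowest degree of $M$ is $0$. Let $F$ be the minimal free resolution of $M$. A nonzero element of $M_0$ induces a homogeneous chain map to $F$ from the Koszul complex on the regular sequence.

Reduce this map modulo $n-c$ general linear forms. We get a map $X\to\overline F$ of complexes of free $P$-modules, where $X$ is as in Lemma~\ref{test}(3) with $q=d$. In degree $0$, the induced map $H_0(W\otimes X)\to H_0(W\otimes\overline F)$ is an inclusion $W_0\to W_0\otimes_KM_0$. By naturality, the image of $\delta_{\overline F}$ has length at least $h$. The source of $\delta_{\overline F}$ has length at most $\beta_p(M)\,\ell(N)$. Now apply Lemma~\ref{test}(2).
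\end{proof}

We now remove all hypotheses on degrees. Homogeneous ideals of $S$ are covered by localizing.

\begin{thm}\label{local}
Let $I$ be an ideal of height $c$ in a regular local ring $R$ containing a field. Let $1\le p<c$ and $A=(c+1)/(p+1)$.
\begin{enumerate}
\item We have
\[\beta_p(R/I)\ \ge\ \frac{A\,(\log A)^p}{(p-1)!\,(p+\log A)}.\]
\item Suppose that $I$ is generated by $g$ elements, and set $\lambda=\log(6g/c)$. If $\log A\ge17\lambda$, then
\[\beta_p(R/I)\ \ge\ (c/p)^{\,p/(45\lambda)}.\]
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Reduction to positive characteristic.} Betti numbers do not increase when we localize at a minimal prime of $I$ of height $c$ and complete. So we may assume that $R=K[[x_1,\ldots,x_c]]$ and that $R/I$ has finite length.

In a monomial basis of $R/I$, the $x_i$ act by commuting nilpotent matrices with entries in a finitely generated subring of $K$. The Betti numbers are determined by the ranks of the differentials in the Koszul complex of these matrices. For each differential, invert a nonzero minor of the largest possible size. Then reduce modulo a maximal ideal of the resulting ring. We obtain a cyclic module of finite length over a finite field with the same Betti numbers. After extending scalars, we may assume that $K$ is algebraically closed of positive characteristic.

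\emph{The basic inequality.} Let $(f)=(f_1,\ldots,f_c)\subseteq I$ be a minimal reduction. Choose $b$ such that $I^{j+b}\subseteq(f)^j$ for all $j\ge0$. Make $R$ a $P$-algebra by $y_i\mapsto f_i$. Then $R$ is free of some finite rank $\nu$ over $K[[y_1,\ldots,y_c]]$, and hence is flat over $P$.

Let $q>b$ be a power of the characteristic, and let $J=I^{[q]}$ be the Frobenius power. Then
\[(f_1^q,\ldots,f_c^q)\subseteq J\subseteq(f)^{q-b}.\]
Frobenius is flat \cite{Kunz}, so the minimal resolution $F$ of $R/J$ has $\rank F_p=\beta:=\beta_p(R/I)$. Take $W$, $N$ and $h$ from Lemma~\ref{test} for this $q$, and set
\[U=W\otimes_PR/J=H_0(W\otimes_PF).\]
The map $P/(y_1^q,\ldots,y_c^q)\to R/J$ lifts to a map from the Koszul complex to $F$. By Lemma~\ref{test}(3), the image of $\delta_F$ contains the image of $W$ in $U$. Naturality makes $\delta_F$ an $R$-linear map, so $\delta_F$ is surjective. Its source is a subquotient of $N\otimes_PF_p$, which has length $\beta\nu\,\ell(N)$. Since $A^{1/q}-1\ge(\log A)/q$, Lemma~\ref{test}(2) gives
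\begin{equation}\label{basic}
\beta\ \ge\ (\log A)^p\cdot\frac{\ell(U)}{\nu hq^p}.
\end{equation}

To estimate $\ell(U)$, filter $V=W\otimes_PR$ by the submodules $V^j=W_{\ge j}\otimes_PR$. Then $U=V/JV$, and
\[\ell(V^j/V^{j+1})=\nu\dim_KW_j,\qquad JV^j\subseteq V^{j+q-b}.\]
By Lemma~\ref{test}(1), as $q\to\infty$ we have, uniformly for $j/q$ bounded,
\begin{equation}\label{limit}
\frac{\dim_KW_j}{hq^{p-1}}=\varphi(j/q)+O(1/q),\qquad\text{where }\varphi(t)=\frac{t^{p-1}}{(p-1)!}\prod_{i=p+1}^c\Big(1+\frac ti\Big).
\end{equation}

\emph{Proof of (1).} The module $U$ surjects onto $V/V^{q-b}$. Letting $q\to\infty$ in \eqref{basic} and using \eqref{limit}, we get $\beta\ge(\log A)^p\int_0^1\varphi(t)\,dt$. For $0<t\le1$,
\[\prod_{i=p+1}^c\Big(1+\frac ti\Big)\ge\prod_{i=p+1}^c\Big(1+\frac1i\Big)^t=A^t\ge A\,t^{\log A},\]
where the last step uses $t-1\ge\log t$. Integrating gives (1).

\emph{Proof of (2).} We use a standard estimate of Golod-Shafarevich type (cf.\ \cite{Froberg}). Give each quotient $Y$ of $V$ the induced filtration, and put $H_Y(u)=\sum_j\ell(Y^j/Y^{j+1})u^j$ for $0<u<1$. For $a\in J$ and all $j$, the sequence
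\[Y/Y^{j-(q-b)}\xrightarrow{\ a\ }Y/Y^j\to Y/(aY+Y^j)\to0\]
is exact. Taking generating functions of lengths gives $H_{Y/aY}(u)\ge(1-u^{q-b})H_Y(u)$. Since $J$ is generated by $g$ elements,
\[H_U(u)\ \ge\ (1-u^{q-b})^g\,\nu\sum_{j\le qp}\dim_KW_j\,u^j.\]
On the other hand, for any $\tau>0$,
\[H_U(u)\ \le\ \nu\sum_{j<q\tau}\dim_KW_j\,u^j+u^{q\tau}\ell(U).\]
Put $u=x^{1/q}$ with $0<x<1$ fixed, and let $q\to\infty$. By \eqref{basic} and \eqref{limit},
\begin{equation}\label{two}
\frac{\beta\,x^\tau}{(\log A)^p}\ \ge\ (1-x)^g\int_0^p\varphi(t)x^t\,dt-\int_0^\tau\varphi(t)x^t\,dt.
\end{equation}

Choose $x=p/(g+p)$ and $\tau=p/(45\lambda)$. Since $p<c\le g$, we have
\[\frac p{2g}\le x\le\frac pc,\qquad(1-x)^g\ge e^{-p},\qquad\lambda\ge\log6>\frac32.\]
For $0\le t\le p$ we have $t/(i+p)\le\log(1+t/i)\le t/i$. Summing over $p<i\le c$ shows that $\prod_i(1+t/i)$ lies between $(c/3p)^t$ and $(c/p)^t$. Therefore
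\[\frac{t^{p-1}e^{-\lambda t}}{(p-1)!}\ \le\ \varphi(t)x^t\ \le\ \frac{t^{p-1}}{(p-1)!}\qquad\text{for }0\le t\le p.\]
The probability density $\lambda^pt^{p-1}e^{-\lambda t}/(p-1)!$ on $(0,\infty)$ has mean $p/\lambda$. By Markov's inequality, the first integral in \eqref{two} is at least $(1-1/\lambda)\lambda^{-p}\ge\frac13\lambda^{-p}$. The second is at most $\tau^p/p!\le(e\tau/p)^p\le\frac16(e\lambda)^{-p}$, because $6e^2<45$. Hence
\[\beta\ \ge\ \frac16\Big(\frac{\log A}{e\lambda}\Big)^px^{-\tau}\ \ge\ \frac16\Big(\frac{17}e\Big)^p\Big(\frac cp\Big)^{\tau}\ \ge\ \Big(\frac cp\Big)^{\tau}.\qedhere\]
\end{proof}

\begin{rmk}
Since $\binom cp\le(ec/p)^p$, Theorems~\ref{degree} and \ref{local}(2) give the bounds $\beta_p\ge\binom cp^\varepsilon$ for $p\le\varepsilon c$ stated in the introduction. Taking $p=\lfloor\log c\rfloor$ in Theorem~\ref{local}(1) gives $\beta_p(R/I)\ge c^{2-o(1)}$ for every ideal of height $c$.
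\end{rmk}

\section{An Example}\label{example}

We close by testing Theorem~\ref{main} against the complexes of \cite{McCullough}. In characteristic $0$ and $8$ variables, that construction gives a minimal free complex with homology of finite length and Betti table
\[
\begin{array}{r|cccccccccc}
 &0&1&2&3&4&5&6&7&8&9\\ \hline
0:&1&8&27&48&42&-&-&-&-&-\\
1:&-&-&-&-&-&42&48&27&8&1
\end{array}
\]
This complex is pure and begins with a free module of rank $1$, yet $27<\binom82$ and $42<\binom84$. So Theorem~\ref{main} does not extend to pure complexes with homology of finite length. The step that fails is Lemma~\ref{subadd}: here $d_5=6>d_4+d_1$.

Lemma~\ref{subadd} also fails for noncyclic modules, since every degree sequence belongs to some Cohen-Macaulay module with a pure resolution \cite{ES}. For $\mathbf d=(0,1,2,3,5,7,8,9,10)$, the least integral multiple of $\pi(\mathbf d)$ has entries
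\[4,\ 25,\ 60,\ 60,\ 42,\ 60,\ 60,\ 25,\ 4,\]
which would violate the conjectured bound (see \cite{BG}). It would be good to find a substitute for subadditivity that applies to pure modules with several generators.

\end{document}
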